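# The limit cycles of the 1:4 resonance equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all configurations of limit cycles of Arnold's 1:4 resonance equation $\dot z=\varepsilon z+Az|z|^2+B\bar z^3$, for all complex $\varepsilon,A,B$. At most two limit cycles surround the origin, counted with multiplicity. The total number of limit cycles is $0$, $1$, $2$ or $5$. In particular, the maximum number of limit cycles of a $\mathbb Z_4$-equivariant cubic vector field is five.

## 1. Introduction

The equation
$$\dot z=\varepsilon z+Az|z|^2+B\bar z^3,\qquad z,\varepsilon,A,B\in\mathbb C, \tag{1}$$
is the general planar vector field of degree at most three that commutes with $z\mapsto iz$. Arnold [4] used it as the model for the loss of stability of a periodic orbit near the 1:4 resonance. This is the one strong resonance whose model equation has resisted a complete analysis; see [8, Chapter 4]. The accepted bifurcation diagram, developed by Arnold, Berezovskaya–Khibnik [5] and Krauskopf [11], rests in part on numerical evidence. A central gap has been the number of limit cycles.

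A *limit cycle* is an isolated periodic orbit. We call a periodic orbit *big* if it surrounds the origin, and *small* otherwise.

### Previous results

* Neishtadt [13] analysed (1) near its Hamiltonian cases, where two big cycles can surround nine equilibria.
* If $|\operatorname{Im}A|\le|B|$, there is at most one big limit cycle, and it is hyperbolic. See [2, 8] for this result, and Wan [15] and Cheng–Sun [7] for work on parts of the parameter space.
* Zegeling [18] proved that there are either no small limit cycles or exactly four hyperbolic ones.
* For $|\operatorname{Im}A|>|B|$, Álvarez, Gasull and Prohens [2] gave two sufficient conditions for uniqueness of the big cycle. Each requires a coefficient of an associated Abel equation to keep its sign. These criteria were extended to $\mathbb Z_{2n}$-equivariant equations in [3, 12].

A recent preprint [14] announces the existence of a finite bound for the number of limit cycles in each degree. To my knowledge, no explicit bound valid for all parameters of (1) was known.

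### Results

The divergence of (1) is $2\operatorname{Re}\varepsilon+4|z|^2\operatorname{Re}A$. If $\operatorname{Re}\varepsilon\operatorname{Re}A\ge0$, it vanishes identically or has a fixed sign, so there are no limit cycles. Up to time reversal, the following theorem covers all other cases.

**Theorem 1.** *Let $\operatorname{Re}A<0<\operatorname{Re}\varepsilon$. The set of limit cycles of (1) is one of the following:*

* *(a) the empty set;*
* *(b) one hyperbolic attracting big cycle;*
* *(c) two hyperbolic big cycles, the inner one repelling and the outer one attracting;*
* *(d) one big cycle of multiplicity exactly two, attracting from the outside;*
* *(e) four hyperbolic repelling small cycles, inside one hyperbolic attracting big cycle.*

*All five cases occur. In cases (c), (d) and (e), each big cycle surrounds nine equilibria, $|\operatorname{Im}A|>|B|$, and*
$$|A\operatorname{Re}\varepsilon-2\varepsilon\operatorname{Re}A|<|B|\operatorname{Re}\varepsilon. \tag{2}$$

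We deduce this from a more general statement. Let $\mathcal T$ be the real span of $1,\cos\phi,\sin\phi$.

**Theorem 2.** *Let $p,q\in\mathbb R$ and $F,G\in\mathcal T$. On the cylinder $\rho>0$, $\phi\in\mathbb R/2\pi\mathbb Z$, the system*
$$\dot\rho=\rho\,(p+\rho F(\phi)),\qquad \dot\phi=q+\rho G(\phi) \tag{3}$$
*has at most two noncontractible limit cycles, counted with multiplicity. It has at most one contractible limit cycle, and such a cycle is hyperbolic.*

This also removes the parameter restrictions for the families studied in [3, 12].

**Corollary 3.** *For $n\ge2$ and all $P,S\in\mathbb C$, the equation*
$$\dot z=Pz^{n-1}\bar z^{n-2}+Sz^n\bar z^{n-1}-\bar z^{2n-1}$$
*has at most two big limit cycles, counted with multiplicity. It has either no small limit cycles or exactly $2n$ hyperbolic ones.*

For (1), the main new results are the bound of two big cycles, the bound on their multiplicity, and the fact that small cycles are always accompanied by exactly one big cycle. Zegeling's theorem is recovered along the way and is not assumed. Arnold's full conjecture also concerns the arrangement of the saddle-connection surfaces in parameter space and the versality of (1). These questions are not addressed here.

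### Method

The starting point is the method of Bravo, Tian and Zhao [6]. One finds an auxiliary function with a single maximum and a single minimum along a periodic orbit, and pairs the two points at each of its levels. A convexity property of the coefficients then determines the sign of the stability integral. Here the auxiliary function is the angular velocity $\dot\phi$, and the convex object is an ellipse traced by two combinations of the coefficients.

A pairing of equal levels was used earlier by Yu, Chen and Liu [16] and Yu, Huang and Liu [17] for the equation $x'=g(t)x^3+f(t)x^2$, together with a rotated parameter; see also [10]. Lemma 7(iii) adapts their argument. Section 3 uses the fixed-sign idea of Álvarez, Gasull and Giacomini [1]. The proofs below rely only on standard planar theory.

## 2. Preliminaries

Suppose first that $q=0$ in (3). A vertical line over a zero of $G$ is invariant, and off these lines $\phi$ is strictly monotone along orbits. So periodic orbits exist only if $G$ has no zero. They then solve the linear equation $d\rho/d\phi=(p+\rho F)/G$, whose return map is affine. Hence there is at most one limit cycle, and it is noncontractible and hyperbolic.

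If $q\ne0$, we divide the vector field by $q$. **In Sections 2–4 we assume $q=1$.** Put
$$u=\log\rho,\qquad w=1+\rho G,\qquad E=F-pG,\qquad N=F+G'.$$
Then $E,N\in\mathcal T$, and direct calculation gives
$$\dot\phi=w,\qquad \dot u=pw+\rho E,\qquad \dot w=\rho\,(Nw-E). \tag{4}$$
The equilibria are the points where $w=E=0$. The divergence in the coordinates $(\phi,u)$ is $\rho N$. Along an orbit we define $Y$, up to a constant, by
$$dY=\rho N\,dt.$$

We use three elementary facts. Here "generic" means "with finitely many exceptions".

* A nonzero element of $\mathcal T$ has at most two zeros per period, counted with multiplicity.
* If a simple closed curve in the plane or cylinder meets a line transversally, then crossings that are consecutive along the line have opposite directions.
* A nonconstant analytic periodic function that takes generic values at most twice per period is *unimodal*: it has exactly one local maximum and one local minimum per period.

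**Lemma 4.**

*(i) On a noncontractible periodic orbit, $w$ has no zero.*

*(ii) On a contractible periodic orbit, $G<0$ and hence $w<1$. The function $w$ has exactly two zeros on the orbit, both simple. A continuous lift of $\phi$ ranges over an interval of length less than $2\pi$.*

*Proof.* At a zero of $w$ on a periodic orbit we have $E\neq0$, so $\ddot\phi=\dot w=-\rho E\ne0$. Thus the zeros of $w$ are simple and are the turning points of $\phi$.

On a vertical line, $w$ is affine in $\rho$ and changes sign at most once. Since crossing directions alternate, a periodic orbit meets a generic vertical line at most twice. For a noncontractible orbit the number of crossings is odd, hence one. So there is no turning point, which proves (i).

For a contractible orbit, the lifted function $\phi(t)$ is periodic. By the crossing bound it is unimodal and its range has length at most $2\pi$. If the length were $2\pi$, the two turning points would have the same value of $E$. This is impossible, because $\dot w=-\rho E$ has opposite signs at them.

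Finally, a vertical line on which $G=0$ is crossed only in the positive direction, so a contractible orbit cannot meet it. Since $G<0$ at the turning points, $G<0$ on the whole orbit. ∎

A noncontractible periodic orbit has one of two *types*: it is *direct* if $w>0$ and *retrograde* if $w<0$. Retrograde orbits exist only if $G<0$ everywhere.

**Orientation convention.** Noncontractible orbits are oriented by increasing $\phi$, and contractible orbits by time. Set
$$\lambda=\oint dY.$$
An orbit is hyperbolic exactly when $\lambda\ne0$. If $\lambda>0$, a direct or contractible orbit is repelling, while a retrograde orbit is attracting.

By (4), $w\,dY=dw+du-p\,d\phi$. Also $w-1=\rho G$. Hence every periodic orbit satisfies
$$\oint w\,dY=-p\oint d\phi,\qquad \oint\frac{w}{w-1}\,dY=\oint\frac NG\,d\phi, \tag{5}$$
where the second identity requires $G\ne0$ on the orbit. For a contractible orbit both right sides vanish, and therefore
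$$\oint\frac{w}{1-w}\,dY=\oint\frac{w^2}{1-w}\,dY=0,\qquad \oint\frac{dY}{1-w}=\lambda. \tag{6}$$

Noncontractible periodic orbits are the $2\pi$-periodic solutions of
$$\frac{du}{d\phi}=p+f(\phi,u),\qquad f=\frac{e^uE}{1+e^uG}. \tag{7}$$
Let $\Pi$ be the return map of (7) from $\phi=0$ to $\phi=2\pi$. We have
$$f_u=\frac{\rho E}{w^2},\qquad f_{uu}=\Big(\frac2w-1\Big)f_u,\qquad f_u\,d\phi=dY-\frac{dw}{w}.$$
Normalize $Y=0$ at $\phi=0$. The variational equation then has the solution $\xi=\exp\int_0^\phi f_u=w(0)e^Y/w$. So $\Pi'=e^\lambda$ at a periodic solution. If $\lambda=0$, then $\xi$ is periodic and
$$\Pi''=\int_0^{2\pi}f_{uu}\,\xi\,d\phi=\oint\Big(\frac2w-1\Big)d\xi=2\oint\frac{w(0)}{w^3}\,e^Y\,dw. \tag{8}$$

Between two orbits of the same type $w$ has no zero, so $\Pi$ is defined on the whole interval between them. Consequently:

$(*)$ *If $\lambda$ has the same nonzero sign on all orbits of one type, there is at most one orbit of that type.*

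**Definition.** The system is *winding* if $\alpha E+\beta N$ changes sign for every $(\alpha,\beta)\ne(0,0)$.

Equivalently, $\phi\mapsto(E,N)$ parametrizes a nondegenerate ellipse with the origin in its interior. In that case $EN'-E'N$ has no zero. We denote its sign by $\sigma$ and write
$$(E,N)=R\,(\cos\psi,\ \sigma\sin\psi),\qquad R>0,\quad \psi'>0,\quad \psi(\phi+2\pi)=\psi(\phi)+2\pi. \tag{9}$$

## 3. Systems that are not winding

**Proposition 5.** *A system that is not winding has at most one limit cycle. Such a cycle is noncontractible and hyperbolic. If in addition $E$ and $N$ are linearly independent, there is no contractible periodic orbit.*

*Proof.* Choose $(\alpha,\beta)\ne(0,0)$ with $M=\alpha E+\beta N\ge0$, and put $\ell=\alpha w+\beta$. By (4),
$$\dot\ell=\rho N\ell-\rho M. \tag{10}$$

*Case 1: $M\not\equiv0$.* This is always the case if $E$ and $N$ are independent. Along a periodic orbit $M$ has isolated zeros, so $e^{-Y}\ell$ is strictly decreasing in time. Thus $\ell$ vanishes for at most one $t\in\mathbb R$, and by periodicity it never vanishes. Dividing (10) by $\ell$, we obtain
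$$\oint h(w)\,dY=\oint h(w)\,\frac{\rho M}{\ell}\,dt \tag{11}$$
for every function $h$ continuous on the range of $w$.

For a contractible orbit, the choice $h=w^2/(1-w)$ contradicts (6). So all periodic orbits are noncontractible. The choice $h=1$ shows that $\lambda$ is nonzero and has the sign of $w\ell$. Uniqueness follows from three subcases.

* Suppose $G$ has a zero. Then all periodic orbits are direct, and $\ell=\alpha+\beta$ over that zero. So $(*)$ applies.
* Suppose $\alpha=0$. Then the divergence $\rho N$ keeps its sign and is nonzero almost everywhere. Two periodic orbits therefore cannot bound an annulus.
* Suppose $G$ has no zero and $\alpha\ne0$. By (5) and (11), every periodic orbit satisfies
$$\int_0^{2\pi}\frac{M}{G\ell}\,d\phi=\int_0^{2\pi}\frac NG\,d\phi.$$
For two distinct orbits, subtraction gives $\int_0^{2\pi}\alpha M(\rho_2-\rho_1)/(\ell_1\ell_2)\,d\phi=0$. This is impossible, since the integrand keeps its sign and is not identically zero.

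*Case 2: $M\equiv0$.* If $G\equiv0$, then $\dot\phi=1$ and $1/\rho$ satisfies a linear equation, which gives the conclusion. Assume $G\not\equiv0$.

By (10), the set $\{\ell=0\}$ is invariant, and on its complement the flow preserves the area form $d\phi\,du/|\ell|$. Every limit cycle therefore lies in $\{\ell=0\}$. If one exists, then $\alpha\neq0$ and $w\equiv c=-\beta/\alpha$ on it.

Since $\phi$ is not constant on the cycle, $c\ne0$ and the cycle is noncontractible. From $\rho G\equiv c-1$ we see that $c\ne1$, that $G$ has no zero, and that the cycle is the curve $\rho=(c-1)/G$. So it is unique.

Since $E=cN$, nearby orbits satisfy the separable equation
$$\frac{dw}{d\phi}=\frac NG\cdot\frac{(w-1)(w-c)}{w}.$$
If $\int_0^{2\pi}N/G\,d\phi=0$, all nearby solutions would be periodic. Hence $\lambda=\frac{c-1}{c}\int_0^{2\pi}N/G\,d\phi\ne0$. ∎

## 4. Winding systems

Throughout this section the given system is winding.

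### 4.1. Pairing points of equal angular velocity

Parametrize a periodic orbit by $s=\phi$ if it is noncontractible, and by $s=t$ otherwise. Then
$$\frac{dw}{ds}=m\,(Nw-E),\qquad \frac{dY}{ds}=mN, \tag{12}$$
where $m=\rho/w$ or $m=\rho$, respectively. In both cases $m$ has no zero.

The function $w$ is not constant, since $cN-E\not\equiv0$ for every $c$. We claim that it is unimodal. By Lemma 4, the image of the orbit in the $(\phi,w)$-plane is either a periodic graph or a Jordan curve of width less than $2\pi$. Its crossings with a generic line $w=c$, ordered by $\phi$, alternate in direction. By (12), the signs of $cN-E$ at these crossings alternate too. Four crossings would give three zeros of $cN-E$ in one period. The number of crossings is even, so it is at most two, and the claim follows.

Let $J=(c_{\min},c_{\max})$ be the interior of the range of $w$. Consider one period that starts at the minimum of $w$. Each $c\in J$ is attained at two parameter values $s_-(c)<s_+(c)$. We use the subscripts $\pm$ for values at these points, with $\phi$ lifted continuously. Define
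$$U(c)=Y_+-Y_-,\qquad \delta(c)=\psi(\phi_+)-\psi(\phi_-).$$
The functions $s_\pm$ are monotone, continuous on $\bar J$, and smooth off a finite set. So $U$ is absolutely continuous, with $U(c_{\min})=\lambda$ and $U(c_{\max})=0$.

**Lemma 6.** *For generic $c\in J$, the number $\sigma U'(c)$ has the sign of $\sin\delta(c)$. For every continuous $h$ on $\bar J$,*
$$\oint h(w)\,dY=-\int_J h(c)\,U'(c)\,dc. \tag{13}$$

*Proof.* Formula (13) is the change of variable $c=w$ on the two monotone arcs. By (12),
$$U'=\frac{N_+}{cN_+-E_+}-\frac{N_-}{cN_--E_-}=\frac{E_+N_--E_-N_+}{(cN_+-E_+)(cN_--E_-)}.$$
The denominator is negative, because $w$ increases on one arc and decreases on the other. By (9), the numerator is $-\sigma R_+R_-\sin\delta$. ∎

### 4.2. Noncontractible orbits

**Lemma 7.** *For each noncontractible periodic orbit there is a number $c_*\in J$ such that the following hold.*

*(i) $\sigma(2\pi p+c_*\lambda)>0$.*

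*(ii) If $G<0$ everywhere and $\kappa=\frac1{2\pi}\int_0^{2\pi}N/G\,d\phi$, then $\sigma c_*\big((1-c_*)\kappa-p\big)>0$.*

*(iii) If $\lambda=0$, then $\sigma\Pi''>0$.*

*In particular, every such orbit is a limit cycle of multiplicity at most two.*

*Proof.* Here $\phi_-$ increases and $\phi_+$ decreases with $c$, so $\delta$ decreases strictly from $2\pi$ to $0$. Define $c_*$ by $\delta(c_*)=\pi$. By Lemma 6, $\sigma U'(c)$ has the sign of $c-c_*$. Hence
$$\sigma\oint(w-c_*)\,k(w)\,dY<0$$
for every continuous $k>0$ on $\bar J$.

Taking $k=1$ and using (5) gives (i). For (ii), note that $w<1$ and take $k=|w|/(1-w)$. Since $w$ has the sign of $c_*$,
$$(w-c_*)\,k(w)=-\operatorname{sgn}(c_*)\Big(w+(1-c_*)\frac{w}{w-1}\Big),$$
and (5) gives (ii).

If $\lambda=0$, then $\sigma U$ vanishes at both ends of $J$. It first decreases and then increases, so $\sigma U<0$ on $J$. By (8),
$$\sigma\Pi''=2\int_J\frac{w(0)}{c^3}\,\sigma\big(e^{Y_-}-e^{Y_+}\big)\,dc>0,$$
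because $w(0)$ and $c$ have the same sign. ∎

**Proposition 8.** *There are at most two periodic orbits of each type, counted with multiplicity. If there are two distinct orbits of one type, then $\sigma(\Pi(v)-v)<0$ between them.*

*Proof.* By Lemma 7, only finitely many orbits of a given type lie between any two of that type. Let $u_1(\phi)<u_2(\phi)$ be consecutive ones, and put $v_i=u_i(0)$. We first prove
$$\sigma(\Pi(v)-v)<0\qquad(v_1<v<v_2). \tag{14}$$

Write $p_0$ for the given value of $p$. We vary $p$ in (7), keeping $E$ and $G$ fixed. This gives systems $S_p$ of the form (3), with $F=E+pG$. They need not all be winding.

Multiply $f$ by a smooth compactly supported function on the cylinder that equals $1$ near the closed strip between $u_1$ and $u_2$, and whose support avoids $\{w=0\}$. The return map $\Pi(v,p)$ of the modified equation is defined everywhere. It satisfies $\Pi_p>0$ and tends to $\pm\infty$ as $p\to\pm\infty$. So there is a unique function $\Lambda$ on $[v_1,v_2]$ with
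$$\Pi(v,\Lambda(v))=v.$$
We have $\Lambda(v_1)=\Lambda(v_2)=p_0$, and $\Lambda\ne p_0$ in between.

For $v_1<v<v_2$, the periodic solution $u$ with initial value $v$ and parameter $\Lambda(v)$ stays in the strip. Indeed, at every zero of $u-u_i$ its derivative would equal the same nonzero number $\Lambda(v)-p_0$, which is impossible for a periodic function. So $u$ is a true orbit of $S_{\Lambda(v)}$, and $\Lambda$ is analytic. Since $\Lambda$ is not constant, each of these orbits is a limit cycle of its system.

Suppose that $\sigma(\Lambda-p_0)<0$ on $(v_1,v_2)$. Let $v_0$ minimize $\sigma\Lambda$, and put $p_1=\Lambda(v_0)$. Implicit differentiation at $(v_0,p_1)$ gives
$$\Pi_v=1,\qquad \sigma\Pi_{vv}=-\Pi_p\,\sigma\Lambda''\le0.$$
Thus $S_{p_1}$ has a nonhyperbolic limit cycle. By Proposition 5 it is winding, and by Lemma 7(iii) its sign is $-\sigma$.

The number $(EN'-E'N)(0)$ depends continuously on $p$, so it vanishes at some $p_*$ strictly between $p_0$ and $p_1$. Then $S_{p_*}$ is not winding. But $\Lambda$ takes the value $p_*$ on both sides of $v_0$, so $S_{p_*}$ has two limit cycles. This contradicts Proposition 5. Hence $\sigma(\Lambda-p_0)>0$ on $(v_1,v_2)$, and (14) follows from $\Pi_p>0$.

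By Lemma 7(iii), $\sigma(\Pi(v)-v)>0$ on both sides of a nonhyperbolic orbit. By (14), such an orbit has no neighbour of its type, so it is the only orbit of that type. At a hyperbolic orbit $\Pi(v)-v$ changes sign, so by (14) it cannot have neighbours of its type on both sides. This proves the bound. ∎

**Proposition 9.** *If both types occur, there is exactly one orbit of each type, and both are hyperbolic.*

*Proof.* Since a retrograde orbit exists, $G<0$ everywhere. The number $1-c_*$ equals some $\theta_1\in(0,1)$ for a direct orbit, and some $\theta_2>1$ for a retrograde orbit. Lemma 7(ii) gives
$$\theta_2\,\sigma\kappa<\sigma p<\theta_1\,\sigma\kappa.$$
Hence $\sigma\kappa<0$, and then $\sigma p<0$. By Lemma 7(i), every noncontractible periodic orbit satisfies $\sigma c_*\lambda>0$. So the sign of $\lambda$ is determined by the type, and $(*)$ applies. ∎

### 4.3. Contractible orbits

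The function $E$ has exactly two zeros per period, both simple. Each gives an equilibrium if and only if $G<0$ there. In the coordinates $(\phi,w)$, the Jacobian at an equilibrium has determinant $\rho E'$ and trace $\rho N$. At such a point, $-E'N=EN'-E'N$ has the sign $\sigma$. So the cylinder contains

* at most one hyperbolic saddle, where $E'<0$, whose trace has the sign $\sigma$;
* at most one node or focus, where $E'>0$;

and no other equilibrium.

**Proposition 10.** *There is at most one contractible periodic orbit. It satisfies $\sigma\lambda>0$, and it surrounds the node or focus and no other equilibrium.*

*Proof.* For such an orbit, $0\in J$ and $c_{\max}<1$. Since $\dot\phi=w$, the function $\phi_-(c)$ decreases for $c<0$ and increases for $c>0$, while $\phi_+(c)$ does the opposite. The two agree at both ends of $J$. So $\delta$ increases strictly from $0$ to $\delta(0)$ and then decreases strictly to $0$. By Lemma 4(ii), $\delta(0)<2\pi$.

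If $\delta(0)\le\pi$, then $\sigma U'>0$ almost everywhere. Formula (13) with $h=w^2/(1-w)$ then contradicts (6). Hence $\delta=\pi$ at exactly two points $c_1<0<c_2$, and $\sigma U'(c)$ has the sign of $(c-c_1)(c-c_2)$. By (13) and (6),
$$0>\sigma\oint\frac{(w-c_1)(w-c_2)}{1-w}\,dY=c_1c_2\,\sigma\lambda.$$
Thus $\sigma\lambda>0$.

By the index theorem, the disc bounded by the orbit contains the node or focus and not the saddle. Two such orbits would therefore bound an annulus without equilibria. After reversing time if necessary, all periodic orbits in this closed annulus would be repelling. This contradicts the Poincaré–Bendixson theorem. ∎

**Proof of Theorem 2.** The case $q=0$ was treated in Section 2. For $q\ne0$, combine Propositions 5, 8, 9 and 10. ∎

**Proof of Corollary 3.** The map $z\mapsto(\rho,\phi)=(|z|^2,2n\arg z)$ is a $2n$-fold covering of the cylinder by $\mathbb C\setminus\{0\}$. The equation reads
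$$\dot z/z=\rho^{n-2}\big(P+S\rho-\rho e^{-i\phi}\big).$$
After division by $\rho^{n-2}$, it projects to a system (3). A contractible cycle lifts to $2n$ small cycles. A noncontractible cycle lifts to one big cycle, whose return map is the $2n$-th iterate of the original one. Iterating an increasing map preserves the multiplicity of a fixed point, so Theorem 2 gives the result. ∎

## 5. Proof of Theorem 1: the list is complete

Write $A=a+ib$ and $\nu=\operatorname{Re}\varepsilon$, so that $a<0<\nu$. By complex conjugation, a positive rescaling of time and a rotation, we may assume $B\ge0$ and $\operatorname{Im}\varepsilon\in\{0,1\}$. These operations preserve the inequalities in Theorem 1.

Put $\rho=|z|^2$ and $\phi=4\arg z$, and divide the vector field by $4$. We obtain (3) with
$$p=\frac\nu2,\qquad q=\operatorname{Im}\varepsilon,\qquad F=\frac{a+B\cos\phi}{2},\qquad G=b-B\sin\phi.$$
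As above, a noncontractible cycle corresponds to one big cycle, and a contractible cycle to four small ones.

**Step 1. If $|A|>B$, all forward orbits are bounded.**

The variable $\zeta=z^2$ satisfies
$$\dot\zeta=2\varepsilon\zeta+2|\zeta|L\zeta,\qquad L\zeta=A\zeta+B\bar\zeta.$$
The real linear map $L$ has trace $2a<0$ and determinant $|A|^2-B^2>0$. So there is a positive definite quadratic form $V$ with $dV(\zeta)L\zeta=-|\zeta|^2$. Then $\dot V\le C|\zeta|^2-2|\zeta|^3$ for some constant $C$, which is negative for large $|\zeta|$.

**Step 2. If there is exactly one big limit cycle and it is hyperbolic, then it is attracting.**

Suppose it is repelling. If it is direct, or if $q=0$, let $\Omega$ be its interior minus the origin, which is a source. If it is retrograde, let $\Omega$ be its exterior. In the latter case $G<0$ everywhere, so $|A|>B$ and Step 1 applies.

In both cases $\dot\phi\ne0$ on $\Omega$. By the Poincaré–Bendixson theorem, an orbit leaving the cycle into $\Omega$ spirals to another big periodic orbit. By analyticity that orbit is a limit cycle, a contradiction.

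If $q=0$, or if the system is not winding, Section 2, Proposition 5 and Step 2 give case (a) or (b). **From now on, $q=1$ and the system is winding.**

**Step 3. Inequality (2) holds and $\sigma=+1$.**

We have
$$2E=a-\nu b+B\cos\phi+\nu B\sin\phi,\qquad 2N=a-B\cos\phi. \tag{15}$$
Winding forces $B>0$. The affine map $(\cos\phi,\sin\phi)\mapsto(2E,2N)$ has determinant $\nu B^2>0$, and it sends the point $(a,\,b-2a/\nu)/B$ to the origin. Hence $\sigma=+1$, and winding is equivalent to
$$a^2+(b-2a/\nu)^2<B^2. \tag{16}$$
This is (2).

**Step 4. Every big periodic orbit is retrograde.**

Put $\rho_0=-\nu/a>0$ and $x=\rho-\rho_0$. Wherever $w\neq0$,
$$\frac{dx}{d\phi}=\frac{\rho}{2w}\,(ax+B\rho\cos\phi),\qquad \frac{d}{d\phi}\Big(\rho+\frac{G\rho^2}{2}\Big)=\frac a2\,\rho x. \tag{17}$$
Suppose there is a direct orbit. The second identity shows that $x\ge0$ somewhere on it. By the first, the derivative of
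$$x\,\exp\Big(-\int_0^\phi\frac{a\rho}{2w}\,d\phi\Big)$$
has the sign of $\cos\phi$. On $[-\pi/2,3\pi/2]$ this function is therefore largest at $\pi/2$, and so $\rho(\pi/2)\ge\rho_0$. Since $w(\pi/2)>0$, we get
$$b-B>-\frac1{\rho(\pi/2)}\ge-\frac1{\rho_0}=\frac a\nu>\frac{2a}\nu.$$
This contradicts (16).

Consequently, if a big cycle exists, then $G<0$ everywhere, that is, $b<-B$. Both zeros of $E$ then give equilibria. These lie on the curve $w=0$, which is inside every retrograde orbit. So each big cycle surrounds nine equilibria.

For retrograde orbits, the return map in forward time is $\Pi^{-1}$. If there are two big cycles, Proposition 8 shows that both are hyperbolic, the inner one repelling and the outer one attracting. If there is a nonhyperbolic big cycle, it is the only big cycle. By Lemma 7(iii) it has multiplicity two, attracts from the outside and repels on the inside.

Together with Step 2, this gives one of the cases (a)–(d) whenever there is no small cycle.

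**Step 5. If there is a small cycle, we are in case (e).**

By Proposition 10 and Step 3, there are exactly four small cycles, and they are hyperbolic and repelling. Each surrounds one node or focus. The only other equilibria are the source at the origin and at most four hyperbolic saddles, all with positive trace.

At a nonzero node or focus we have $E=0$, $E'>0$ and $G<0$. Hence, at that point,
$$0<2(EG'-E'G)=2(FG'-F'G)=B\,(b\sin\phi-a\cos\phi-B)\le B\,(|A|-B).$$
So $|A|>B$, and all forward orbits are bounded by Step 1.

Call a point *free* if it is not the origin, lies outside the four closed discs bounded by the small cycles, and lies on no stable manifold of a saddle. These manifolds have measure zero, so free points are dense outside the discs.

By the Poincaré–Bendixson theorem, the $\omega$-limit set of a free point is a periodic orbit or a polycycle whose vertices are saddles. At each saddle the eigenvalues $-\mu_s<0<\mu_u$ satisfy $\mu_s/\mu_u<1$, because the trace is positive. The classical stability criterion for hyperbolic polycycles [9] says that a polycycle is repelling when the product of these ratios is less than one. So the $\omega$-limit set is not a polycycle. It is not a small cycle either, since those repel.

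Thus every free point is attracted to a big cycle. In particular, a big cycle exists. Let $\Gamma$ be the innermost one. A free point inside $\Gamma$ must be attracted to $\Gamma$, so $\Gamma$ attracts on its inner side. By Step 4, this excludes both a pair of big cycles and a double big cycle. Hence $\Gamma$ is the only big cycle, and it is hyperbolic and attracting. It surrounds all nine equilibria, and therefore the four small cycles. This is case (e).

## 6. Proof of Theorem 1: all cases occur

The existence of these configurations is not new; compare [11, 13]. We include short proofs for completeness.

**Cases (a) and (b).** For $(\varepsilon,A,B)=(1,-1,1)$ we have $q=0$ and $G$ has a zero, so there is no periodic orbit. For $(\varepsilon,A,B)=(1+i,-1,0)$, the unit circle is the only limit cycle, and it is hyperbolic.

**Cases (c) and (d).** Take
$$B=1,\qquad A=-\eta-\tfrac54i,\qquad \varepsilon=\eta\rho_0+i,$$
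with $\rho_0>0$ and $\eta>0$ small. Put $g=\frac54+\sin\phi$ and $K=\frac12g\rho^2-\rho$. By (17),
$$\frac{dK}{d\phi}=\frac\eta2\,\rho\,(\rho-\rho_0).$$
For $h>-\frac29$, the level $K=h$ in the region $w<0$ is the closed curve
$$\rho=r_h(\phi)=\frac{1+\sqrt{1+2gh}}{g}.$$
Let $I_j(h)=\int_0^{2\pi}r_h^{\,j}\,d\phi$ and $Q=I_2/I_1$. The increment of $K$ over one period, starting from $K=h$, is
$$D(h)=\frac\eta2\,I_1(h)\,\big(Q(h)-\rho_0+O(\eta)\big),$$
uniformly for $(h,\rho_0)$ in compact sets.

By the Cauchy–Schwarz inequality,
$$Q\ge\frac{I_1}{2\pi}\ge\frac1{2\pi}\int_0^{2\pi}\frac{d\phi}{g}=\frac43.$$
The first inequality also shows that $Q\to\infty$ as $h\to\infty$.

As $h\downarrow-\frac29$, the function $1+2gh$ tends to $\frac49(1-\sin\phi)$. So the integral of $\partial_hr_h=(1+2gh)^{-1/2}$ diverges, and its mass concentrates at $\phi=\pi/2$, where $r_h\to\frac49$. Hence $I_2'/I_1'\to\frac89<\frac43$, and
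$$Q'=\frac{I_1'}{I_1}\Big(\frac{I_2'}{I_1'}-Q\Big)<0$$
near $h=-\frac29$.

We can therefore choose $h_1<h_2<h_3$ and a number $\rho_1$ with $Q(h_2)<\rho_1<\min\{Q(h_1),Q(h_3)\}$. For fixed small $\eta$:

* $D(h_1)>0$ and $D(h_3)>0$ for all $\rho_0\in[1,\rho_1]$;
* $D>0$ on $[h_1,h_3]$ for $\rho_0=1$;
* $D(h_2)<0$ for $\rho_0=\rho_1$.

For $\rho_0=\rho_1$ there are thus two big limit cycles, which is case (c). For some intermediate $\rho_0$, the minimum of $D$ on $[h_1,h_3]$ is zero and is attained at an interior point. This gives a nonhyperbolic big limit cycle, which is case (d).

**Case (e).** Take $\varepsilon=1+i$, $A=-\frac35+ib$ and $B=1$. For $b=-2$, consider the angle with $(\cos\phi,\sin\phi)=(-\frac35,-\frac45)$. By (15), at this angle
$$E=N=0,\qquad E'=\tfrac1{10},\qquad N'=-\tfrac25,\qquad G=-\tfrac65.$$
So there is an equilibrium with nonzero purely imaginary eigenvalues. The system is not winding, and $E,N$ are linearly independent. By Proposition 5 the equilibrium is not a centre, so it is an attracting or repelling weak focus.

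As $b$ passes through $-2$, the angle of the equilibrium moves with derivative $d\phi/db=5$. Since $N'\ne0$, the trace $\rho N$ changes sign. On the side where the linear stability is opposite to that of the weak focus, the Poincaré–Bendixson theorem gives a small limit cycle. By Section 5 we are then in case (e). This completes the proof of Theorem 1. ∎
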